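\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ov}{\operatorname{ov}}
\newcommand{\gt}{\langle t\rangle}
\newcommand{\ncl}[1]{\langle\hspace{-.7mm}\langle #1\rangle\hspace{-.7mm}\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{q}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Universal $\Out(F_n)$-dynamics on the space of $n$-generated simple groups}
\author{Claude}
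\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $n\ge 2$. We prove that every action of $\Out(F_n)$ on a zero-dimensional compact metrizable space embeds in the space $\G_n$ of $n$-generated marked groups so that the image consists of infinite simple groups and each orbit becomes an entire isomorphism class. In particular, $\G_n$ carries non-atomic, mixing probability measures that are invariant under the whole isomorphism relation and concentrated on simple groups. We also obtain infinite simple groups $G$ of rank $n$ such that $G\times G$ has rank $n+1$, which answers a question of Wiegold, and we show that isomorphism of $2$-generated simple groups is a universal countable Borel equivalence relation.
\end{abstract}

\section{Introduction}

Fix $n\ge 2$ and a basis $a_1,\ldots,a_n$ of the free group $F_n$. A group equipped with a generating $n$-tuple is called an \emph{$n$-generated marked group}. Up to isomorphism, it is described by a normal subgroup of $F_n$, so marked groups form a closed subset $\G_n$ of $2^{F_n}$. This zero-dimensional compact metrizable space goes back to Grigorchuk \cite{Gri}. The natural action of $\Out(F_n)$ on $\G_n$ changes the tuple by Nielsen moves and keeps the group. Hence every \emph{isomorphism class}
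$$
[G]_n=\{N\lhd F_n\mid F_n/N\cong G\}
$$
is a union of orbits.

Answering a question of Grigorchuk, Osin \cite{Osi} constructed non-atomic, $\Out(F_n)$-invariant, mixing probability measures on $\G_n$. They come from his main result, \cite[Theorem 1.4]{Osi}, which embeds the Bernoulli shift $2^{\Out(F_n)}$ in $\G_n$ continuously and equivariantly. The groups in the image are the quotients of one group by certain subgroups of an abelian normal subgroup. The construction does not determine which of them are isomorphic or what other markings they have. Since a random group should ideally not prefer one marking to another, this leads to the following problem.

\begin{q}\label{q1}
Which dynamical systems embed in $\Out(F_n)\curvearrowright\G_n$? Can they be embedded so that orbits become entire isomorphism classes, and can the groups be simple?
\end{q}

For the one-point system, this is an old problem. Let $\rk(G)$ denote the least number of generators of $G$. Wiegold and Wilson \cite{WW} proved that $\rk(G^k)\le \rk(G)+1$ for all $k$ whenever $G$ is finitely generated, infinite, and simple. Wiegold observed that, for such a group of rank $n$, we have $\rk(G\times G)=n+1$ exactly when $[G]_n$ is a single point. We refer to the introduction of \cite{CF} for the history of the next question.

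\begin{q}[Wiegold]\label{q2}
Is there a finitely generated infinite simple group $G$ with $\rk(G\times G)>\rk(G)$?
\end{q}

Wiegold also proposed two weaker problems: to find an infinite simple group for which $[G]_n$ contains a fixed point \cite[6.45]{Kou}, and one for which $[G]_2$ is a single orbit \cite[16.100]{Kou}. The first was solved by Coulon and Fournier-Facio \cite{CF}. The analogue of the second for $n\ge 4$ was solved by Garion and Glasner \cite{GG}.

Our main result answers both questions.

\begin{thm}\label{main}
Let $n\ge 2$ and let $\Out(F_n)$ act by homeomorphisms on a zero-dimensional compact metrizable space $\Omega$. There is a continuous, injective, $\Out(F_n)$-equivariant map $\Omega\to\G_n$, $\xi\mapsto N_\xi$, such that every group $G_\xi=F_n/N_\xi$ has the following properties.
\begin{enumerate}
\item[(a)] $G_\xi$ is an infinite, torsion-free, simple group of rank $n$.
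\item[(b)] Every $n$-tuple in $G_\xi$ either is Nielsen equivalent to the image of $(a_1,\ldots,a_n)$ or generates a proper free subgroup.
\item[(c)] $[G_\xi]_n=\{N_{\alpha\xi}\mid\alpha\in\Out(F_n)\}$, and $\Out(G_\xi)$ is isomorphic to the stabilizer of $\xi$ in $\Out(F_n)$.
\end{enumerate}
\end{thm}

The assumptions on $\Omega$ are necessary for a compact system to embed in $\G_n$. Thus the theorem describes all subsystems of $\G_n$ up to conjugacy. For $\Omega=2^{\Out(F_n)}$, it adds properties (a)--(c) to Osin's theorem.

We call a measure $\mu$ on $\G_n$ \emph{isomorphism-invariant} if $\mu(B)=\mu(B')$ whenever there is a Borel bijection between Borel sets $B$ and $B'$ that preserves the isomorphism types of groups. This implies $\Out(F_n)$-invariance.

\begin{cor}\label{Cor1}
Every measure preserving action of $\Out(F_n)$, $n\ge2$, on a standard probability space is isomorphic to the action on $(\G_n,\mu)$ for some isomorphism-invariant measure $\mu$ concentrated on infinite simple groups. There are $2^{\aleph_0}$ non-atomic, mixing probability measures of this kind.
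\end{cor}

The next corollary answers Question \ref{q2} in every rank, as well as \cite[16.100]{Kou}.

\begin{cor}\label{Cor2}
For every $n\ge2$, there is an infinite simple group $G$ of rank $n$ such that $\Aut(G)$ acts transitively on generating $n$-tuples. In particular, $\rk(G^k)=n+1$ for all $k\ge 2$.
\end{cor}

Isomorphism of finitely generated groups is a universal countable Borel equivalence relation \cite{TV}. Thomas \cite{Tho} showed that its restriction to simple groups is not smooth and conjectured that it is universal too.

\begin{cor}\label{Cor3}
For every $n\ge 2$, isomorphism of simple groups in $\G_n$ is a universal countable Borel equivalence relation.
\end{cor}

The idea of imposing relations inside $\Aut(F_n)$ comes from \cite{Osi}, and that of iterating this to achieve simplicity comes from \cite{CF}. Both papers use the acylindrical hyperbolicity of $\Aut(F_n)$ proved by Genevois and Horbez \cite{GH}. To control generating tuples, we adapt the graph minimization method of Arzhantseva and Olshanskii \cite{AO}, by which Kapovich and Schupp \cite{KS} established Nielsen uniqueness for generic finite presentations (see also \cite{Kap}). Earlier constructions of simple groups with restrictions on their generating sets are due to Guba \cite{Gub} and to Osin and Thom \cite{OT}.

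The difficulty is that the method of \cite{AO} must be applied to all automorphic images of a relator at once, and then infinitely many times in succession. For the first purpose, we construct a hyperbolic Cayley graph of $\Aut(F_n)$ in which reduced words of $F_n$ hardly backtrack. For the second, we find words that cannot be read in small graphs of proper $n$-generated subgroups, and we show that this property survives the addition of suitable relations.

Section \ref{Sec:Pre} contains the geometric tools. Theorem \ref{main} is proved in Section \ref{Sec:Proof}, and the corollaries are derived in Section \ref{Sec:App}.

\section{Preliminaries}\label{Sec:Pre}

\paragraph{2.1. Overlaps in hyperbolic graphs.}
Graphs are connected and carry the path metric $d$; they need not be locally finite. For $\kappa\ge1$, a graph is \emph{$\kappa$-hyperbolic} if its geodesic triangles are $\kappa$-slim. The constants implied by $O(\cdot)$ are absolute, while $O_L(1)$ denotes a quantity bounded in terms of $L$ only. We freely use tree approximation \cite{CDP}: in a $\kappa$-hyperbolic graph, a bounded number of points together with geodesics joining them is isometric to a tree up to an additive error $O(\kappa)$.

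The \emph{overlap} of two pairs of points is
$$
\omega(x,y;z,w)=\tfrac12\,\big|d(x,z)+d(y,w)-d(x,w)-d(y,z)\big|.
$$
If a pair is replaced by a set, as in $\omega(x,y;Z)$ or $\omega(W;Z)$, we take the supremum over all pairs in that set. Note that $\omega(x,y;Z)$ is a pseudometric in $x,y$ bounded by $d(x,y)$.

In a tree, $\omega(x,y;z,w)$ is the length of $[x,y]\cap[z,w]$. In a $\kappa$-hyperbolic graph, we say that a path \emph{follows} another one if it stays $O(\kappa)$-close to it. The following statements hold up to an error $O(\kappa)$. The overlap $\omega(x,y;z,w)$ is the length of the part of $[x,y]$ that follows $[z,w]$. Overlaps do not change if we add to a set all geodesics between its points. If $Z$ is $O(\kappa)$-quasiconvex, $\omega(x,y;Z)$ is the distance between the nearest point projections of $x$ and $y$ to $Z$.

A path is \emph{$\kappa$-straight} if $d(x,y)+d(y,z)\le d(x,z)+2\kappa$ whenever it visits vertices $x,y,z$ in this order. The \emph{span} of a path is the distance between its ends. A $\kappa$-straight path runs along the geodesic with the same ends, monotonically up to $O(\kappa)$. In tree approximation arguments, it can therefore be treated as a geodesic, with span in place of length.

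\begin{lem}\label{Lem:broken}
Let $p$ be a finite or bi-infinite concatenation of geodesic sides in a $\kappa$-hyperbolic graph, and call every second side long. Suppose that each long side has overlap at most $\kappa$ with the adjacent sides and with the next long side. If all long sides are longer than a sufficiently large absolute multiple of $\kappa$, then $p$ is $O(\kappa)$-straight.
\end{lem}

\begin{proof}
By tree approximation, any three consecutive sides form a $(1,O(\kappa))$-quasi-geodesic. It remains to apply the local-to-global principle for quasi-geodesics \cite[Chapter 3]{CDP}.
\end{proof}

\paragraph{2.2. Small cancellation.}
Let a group $H$ act on a $\theta$-hyperbolic graph $Y$, freely on the vertices. Let $\R$ be an $H$-invariant family of bi-infinite $\theta$-straight paths, called \emph{relator lines}. Assume that $H$ is generated by elements $\tau_\ell$, $\ell\in\R$, where $\tau_\ell$ shifts $\ell$ along itself, and that for some $L$ we have
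\begin{equation}\label{Eq:SC}
\tau_{h\ell}=h\tau_\ell h^{-1},\qquad |d(z,\tau_\ell z)-L|\le\theta,\qquad \omega(\ell;\ell')\le3\theta
\end{equation}
for all $h\in H$, all distinct $\ell,\ell'\in\R$, and all $z\in\ell$. We write $\ov(Z)=\sup_{\ell\in\R}\omega(Z;\ell)$ and note that $\ov(x,y)$ is a pseudometric. Bars denote images in $\bar Y=H\backslash Y$.

The next proposition belongs to standard small cancellation theory \cite{Del,DGO,Ols}. We include a proof since we need this particular form. The argument for (a) is a version of the windmill construction of Dahmani, Guirardel, and Osin \cite{DGO}.

\begin{prop}\label{Prop:SC}
There is an absolute constant $C_1$ such that the following holds for all vertices $x,y,z,w$ of $Y$, provided $L/\theta$ exceeds a sufficiently large absolute constant.
\begin{enumerate}
\item[(a)] $\ov(x,hx)\ge L-O(\theta)$ for all $h\in H\setminus\{1\}$.
\item[(b)] If $\omega(x,y;\ell)\ge L/2+C_1\theta$ for some $\ell\in\R$, then one of $\tau_\ell^{\pm1}y$ is closer to $x$ than $y$ is.
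\item[(c)] $\bar Y$ is $O_L(1)$-hyperbolic.
\item[(d)] If $\ov(x,y)\le L-C_1\theta$, the image of $[x,y]$ is at Hausdorff distance $O_L(1)$ from any geodesic $[\bar x,\bar y]$.
\item[(e)] If $\ov(x,y)\le 2L/3$ and $\ov(z,w)\le L/10$, then
$$\omega(\bar x,\bar y;\bar z,\bar w)\le\sup_{h\in H}\omega(x,y;hz,hw)+O_L(1).$$
\end{enumerate}
\end{prop}

\begin{proof}
(a) Fix an absolute constant $R\ge1$ such that a relator line at distance more than $R\theta$ from a $2\theta$-quasiconvex set has overlap $O(\theta)$ with it. For $\mathcal S\subseteq\R$, put $H_{\mathcal S}=\langle\tau_\ell\mid\ell\in\mathcal S\rangle$. We call $(W,\mathcal S)$ a \emph{windmill} if $W$ is a $2\theta$-quasiconvex set containing $x$, both $W$ and $\mathcal S$ are $H_{\mathcal S}$-invariant, and $\omega(W;\ell)\le B\theta$ for all $\ell\notin\mathcal S$. The absolute constant $B\ge 1$ will be specified below; until then, implied constants do not depend on it. Clearly $(\{x\},\emptyset)$ is a windmill.

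Given a windmill, let $W^+$ be the $R\theta$-neighborhood of $W$ and let $\mathcal T$ consist of the lines in $\R\setminus\mathcal S$ that meet $W^+$. Put $H'=H_{\mathcal S\cup\mathcal T}$ and $\mathcal S'=H'(\mathcal S\cup\mathcal T)$, so that $H_{\mathcal S'}=H'$. The union $W'$ of all geodesics with ends in $H'W^+$ is $2\theta$-quasiconvex and $H'$-invariant. We claim that $(W',\mathcal S')$ is a windmill.

Since $\mathcal T$ is $H_{\mathcal S}$-invariant, every $h\in H'$ lies in a coset $\tau_{\ell_1}^{j_1}\cdots\tau_{\ell_m}^{j_m}H_{\mathcal S}$ with $\ell_i\in\mathcal T$, $\ell_i\ne\ell_{i+1}$, and $j_i\ne0$. Let $h_i$ be the product of the first $i$ factors and choose $z_i\in\ell_i\cap W^+$. For $y\in W^+$ and $y'\in hW^+$, consider the broken geodesic through
$$
y,\ z_1,\ h_1z_1,\ h_1z_2,\ h_2z_2,\ \ldots,\ h_mz_m,\ y'.
$$
The sides $[h_{i-1}z_i,h_iz_i]$ have length at least $L-O(\theta)$ and have their ends on the lines $h_{i-1}\ell_i=h_i\ell_i$, consecutive ones of which are distinct. We declare these sides long. Every other side has both ends in some $h_iW^+$. By Lemma \ref{Lem:broken}, the broken geodesic is $O(B\theta)$-straight. In particular,
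\begin{equation}\label{Eq:wind}
\ov(x,hx)\ge L-O(B\theta)\quad\text{for all } h\in H'\setminus H_{\mathcal S}.
\end{equation}

Let $\ell\notin\mathcal S'$. This line misses every $h_iW^+$ and differs from every $h_i\ell_i$, so it has overlap $O(\theta)$ with each side. As $L$ is much larger than $B\theta$, the geodesic $[y,y']$ passes $O(\theta)$-close to the midpoints of the long sides, in order. Between two consecutive midpoints, it follows some $h_i\ell_i$ for a distance at least $L/3$. Therefore, the part of $[y,y']$ that follows $\ell$ passes at most one midpoint. Up to $O(\theta)$, this part lies between two points of the broken geodesic joined by at most five sides. Thus $\omega(y,y';\ell)=O(\theta)$, and hence $\omega(W';\ell)=O(\theta)$. Taking $B$ larger than the last implied constant proves the claim.

When the construction is iterated, every relator line eventually enters $\mathcal S$, because $W'\supseteq W^+$. So (a) follows from (\ref{Eq:wind}).

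(b) This is immediate from tree approximation.

(c) Suppose that all subpaths of length at most $L$ of a non-trivial closed path in $\bar Y$ are geodesic. Its lift is an $L$-local geodesic, hence an $O(\theta)$-straight path with distinct ends $x$ and $hx$. By (a), the lift has a subpath of length $\lfloor 3L/4\rfloor$ that follows a relator line. By (b), the image of this subpath is not geodesic, a contradiction. Thus every non-trivial closed path in $\bar Y$ can be shortened using one loop of length at most $2L$. This linear isoperimetric inequality implies (c) by \cite[Theorem III.H.2.9]{BH}.

For the remaining parts, we need the following claim, in which $\gamma$ is a suitable absolute multiple of $\theta$ and $C_1\theta$ is much larger than $\gamma$.

\smallskip
\emph{Let $p=[x,y]$ and $q=[x',y']$ be geodesics with $x'\in Hx$, $d(y,y')\le\gamma$, and $\ov(p),\ov(q)\le L-C_1\theta/2$. Then $p=p_0c_1p_1\cdots c_mp_m$, where each $p_i$ follows a single $H$-translate of $q$, and each $c_i$ follows a relator line and has length between $L-\ov(q)-O(\theta)$ and $L$.}
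\smallskip

We argue by induction on the length of $p$. If $x=x'$, take $p_0=p$. Otherwise (a) gives a relator line $\ell$ such that $d(\pi x,\pi x')\ge L-O(\theta)$, where $\pi$ is the projection to $\ell$. The bounds on $\ov(p)$ and $\ov(q)$ force $\pi y$ and $\pi y'$ to lie between $\pi x$ and $\pi x'$, at distance at least $C_1\theta/4$ from both. Hence $p=[x,y_1]\,c\,p'$, where $c$ follows $\ell$ from $\pi x$ to $\pi y$ and has the required length, and $p'$ follows $q$. Let $\tau$ be the one of $\tau_\ell^{\pm1}$ that moves $\pi x$ towards $\pi x'$. Up to $O(\theta)$, the point $\tau\pi x$ lies between $\pi y'$ and $\pi x'$. Therefore $d(\tau y_1,y_1')=O(\theta)$ for some vertex $y_1'\in q$. This bound does not depend on $\gamma$, and we choose $\gamma$ to exceed it. The inductive hypothesis, applied to $[x,y_1]$ and $\tau^{-1}[x',y_1']$, proves the claim.

(d) Let $q$ be the lift of $[\bar x,\bar y]$ ending at $y$. By (b), $\ov(q)\le L/2+O(\theta)$. The claim shows that the image of $[x,y]$ lies in the $2L$-neighborhood of $[\bar x,\bar y]$. Since this image is a path with the same ends, the Hausdorff distance is $O(L)$.

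(e) We may assume that the overlap $\omega_0$ on the left is large in terms of $L$. By (c) and (d), there are vertices $u,u'\in[x,y]$ and $v,v'\in[z,w]$ with $d(\bar u,\bar v),d(\bar u',\bar v')=O_L(1)$ and $d(v,v')\ge\omega_0-O_L(1)$. Choose $b\in Hu$ closest to $v$ and $b'\in Hu'$ closest to $v'$. For any $\ell\in\R$, both $\omega(b,v;\ell)$ and $\omega(b',v';\ell)$ are at most $L/2+C_1\theta$ by (b). They cannot both exceed $C_1\theta$, as then $\ell$ would pass within $O_L(1)$ of $v$ and $v'$, whereas $\ov(v,v')\le L/10+O(\theta)$. Hence $p=[b,b']$ satisfies $\ov(p)\le 3L/5+O(\theta)$.

Apply the claim to $p$ and the translate of $[u,u']$ ending at $b'$. Each $c_i$ is longer than $L/4$. Apart from two end pieces of length $O_L(1)$, the geodesic $p$ follows $[v,v']$ and so contains no $c_i$. Thus a single translate of $[u,u']$ follows $[v,v']$ for a distance at least $\omega_0-O_L(1)$.
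\end{proof}

\section{Proof of the main theorem}\label{Sec:Proof}

We write $F=F_n$ and $A=\Aut(F)$, and we identify $F$ with the group of inner automorphisms, so that $\alpha(g)=\alpha g\alpha^{-1}$. Let $T$ be the Cayley tree of $F$ and let $[g,h]_T$ denote its geodesics. A reduced word in $a_1^{\pm1},\ldots,a_n^{\pm1}$ is \emph{full} if it contains every reduced word of length $2$.

\paragraph{3.1. A hyperbolic Cayley graph of $\Aut(F_n)$.}
The group $A$ acts on $\partial T$ by homeomorphisms, extending the action of $F$. A \emph{half-tree} is a component of the complement of an open edge in $T$. For a letter $y$, let $T_y$ be the half-tree of words beginning with $y$. For $\alpha\in A$, the $2n$ clopen sets $\alpha(\partial T_y)$ partition $\partial T$; we call them \emph{$\alpha$-parts}.

Say that $\alpha,\beta\in A$ are \emph{apart} if there are an $\alpha$-part and a $\beta$-part that intersect and together cover $\partial T$. This relation is symmetric and invariant under left multiplication. Let $S$ be the set of non-trivial elements of $A$ that are not apart from $1$. Then $S=S^{-1}$. Also $a_i\in S$, since the only $1$-part and $a_i$-part that cover $\partial T$ are $\partial T_{a_i}$ and its complement.

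A half-tree is \emph{$\alpha$-mixed} if its boundary meets at least two $\alpha$-parts. The \emph{core} $C(\alpha)$ is the set of all $g\in F$ such that every half-tree containing $g$ is $\alpha$-mixed. (This is a variant of a fiber of Guirardel's core \cite{Gui}.) Clearly $C(g\alpha)=gC(\alpha)$ and $C(g)=\{g\}$ for $g\in F$. Part (c) below is a form of Whitehead's cut vertex argument \cite{Whi}.

\begin{lem}\label{Lem:core}
Let $\alpha,\beta\in A$.
\begin{enumerate}
\item[(a)] $C(\alpha)$ is the vertex set of a non-empty finite subtree, and none of its elements is apart from $\alpha$. A half-tree is $\alpha$-mixed if and only if it meets $C(\alpha)$.
\item[(b)] If $\alpha$ and $\beta$ are not apart, then $C(\alpha)$ and $C(\beta)$ are at distance at most $1$ in $T$.
\item[(c)] No path in $C(\alpha)$ is labelled by a full word.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The core is an intersection of half-trees, and it is finite because the $\alpha$-parts are clopen. It contains the median of any three boundary points from distinct $\alpha$-parts. If $g\in C(\alpha)$, the complement of each $g$-part is the boundary of a half-tree containing $g$, so it lies in no $\alpha$-part. Thus $g$ is not apart from $\alpha$.

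Half-trees meeting $C(\alpha)$ are mixed by definition. Let $Y$ be a half-tree missing $C(\alpha)$ and let $v$ be its vertex closest to $C(\alpha)$. Some half-tree $Y'\ni v$ is not mixed. It misses $C(\alpha)$ and hence contains $Y$. So $Y$ is not mixed.

(b) Suppose that the shortest path from $C(\alpha)$ to $C(\beta)$ has an interior vertex $v$. The first and the last edges of this path cut off half-trees $Y$ and $Y'$ containing $v$. Their boundaries intersect and cover $\partial T$. By (a), $\partial Y$ lies in an $\alpha$-part and $\partial Y'$ lies in a $\beta$-part. Hence $\alpha$ and $\beta$ are apart.

(c) We may assume that $C(\alpha)$ has an edge and, after translating, that $1$ is a leaf of $C(\alpha)$ with neighbor $z$. The half-trees $T_y$ with $y\ne z$ are not $\alpha$-mixed, while the half-tree complementary to $T_z$ is. So there are letters $y,y'\ne z$ such that $\partial T_y$ and $\partial T_{y'}$ lie in distinct $\alpha$-parts $P$ and $P'$.

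Suppose that $y^{-1}y'$ labels a path in $C(\alpha)$. Then $y,y'\in C(g\alpha)$ for some $g\in F\setminus\{1\}$. As $g'=\alpha^{-1}g\alpha$ is a non-trivial element of $F$, some $1$-part and some $g'$-part cover $\partial T$. Applying $\alpha$, we see that some $\alpha$-part and some $g\alpha$-part $Q$ cover $\partial T$. Thus $Q$ contains $P$ or $P'$, and one of $T_y,T_{y'}$ is not $g\alpha$-mixed. This contradicts $y,y'\in C(g\alpha)$.
\end{proof}

By (a), $S$ generates $A$. Let $X$ be the Cayley graph of $A$ with respect to $S$, and let $|\alpha|=d(1,\alpha)$ be the corresponding length. The graph $X$ contains $T$, and each vertex $\alpha$ is within distance $1$ of every element of $C(\alpha)$.

\begin{lem}\label{Lem:X}
The graph $X$ is $O(1)$-hyperbolic, and geodesics of $T$ are $1$-straight in $X$. If $[g,h]_T$ contains $k$ edge-disjoint subpaths with full labels, then $d(g,h)\ge k$.
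\end{lem}

\begin{proof}
Let $p$ be any path in $X$ from $g\in F$ to $h\in F$. By Lemma \ref{Lem:core}(b), the cores of the vertices of $p$ cover the vertices of $[g,h]_T$. Thus $[g,h]_T$ lies in the $1$-neighborhood of $p$, which gives straightness. It also follows that each geodesic $[\alpha,\beta]$ of $X$ is at Hausdorff distance $O(1)$ from $[g,h]_T$ for any $g\in C(\alpha)$ and $h\in C(\beta)$. Hence triangles in $X$ are uniformly slim. Finally, $k$ edge-disjoint full subpaths provide $k+1$ vertices of $[g,h]_T$, no two of which lie in the same core by Lemma \ref{Lem:core}(c). So $p$ has at least $k+1$ vertices.
\end{proof}

\begin{lem}\label{Lem:t}
There is a full cyclically reduced word $t$, not a proper power, such that $\alpha(t)=t^{\pm1}$ implies $\alpha\in\gt$ for all $\alpha\in A$.
\end{lem}

\begin{proof}
By \cite[Theorems 1 and 2]{KSS}, the proportion of cyclically reduced words $t$ of length at most $m$ with the following properties tends to $1$: the word is not a proper power, its stabilizer in $A$ is $\gt$, and every cyclically reduced word of the same length in its $A$-orbit is obtained from it by a cyclic shift and an automorphism permuting $a_1^{\pm1},\ldots,a_n^{\pm1}$. If $t^{-1}$ is obtained in this way, then $t$ is determined by the shift, the permutation, and a cyclic subword of length at most $m/2+1$. The proportion of such words tends to $0$, as does the proportion of words that are not full.
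\end{proof}

We fix such a word $t$. By Lemma \ref{Lem:X}, $|t^k|\ge|k|$ for all $k\in\ZZ$. A \emph{period} of the axis of $f\in F\setminus\{1\}$ in $T$ is a segment $[p,fp]_T$ with $p$ on the axis.

\begin{lem}\label{Lem:per}
Let $g,h\in F$, $\alpha\in A$, and $k\ge1$. If the intersection of $[g,h]_T$ with the axis of $\alpha(t)$ is shorter than $k$ periods, then $\omega(g,h;\alpha\gt)=O(k|t|)$ in $X$.
\end{lem}

\begin{proof}
Put $f=\alpha(t)$, take $c\in C(\alpha)$, and let $p$ be the projection of $c$ to the axis of $f$ in $T$. Since $f\alpha=\alpha t$, we have $d(c,fc)\le|t|+2$. The points $p$ and $fp$ lie on $[c,fc]_T$, so $d(c,p)$ and $d(p,fp)$ are $O(|t|)$. Hence $\alpha t^i=f^i\alpha$ is $O(|t|)$-close to $f^ip$ for all $i$. By straightness, $\omega(g,h;f^ip,f^jp)$ equals, up to $O(1)$, the span in $X$ of $[g,h]_T\cap[f^ip,f^jp]_T$. This span is $O(k|t|)$.
\end{proof}

\paragraph{3.2. Admissible families of normal subgroups.}
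We first construct the unreadable words mentioned in the introduction. Fix distinct full words $f_0,f_1$ of the same length, both beginning with $a_1$. A \emph{tile of type} $\varepsilon\in\{0,1\}$ is a reduced word $f_\varepsilon z$, where $z$ has $7$ letters and ends with $a_1$. Let $b$ be the number of letters in a tile. A \emph{test word} is a product of tiles whose types form an initial segment of the Thue--Morse sequence.

Test words are reduced, and all their subwords with $2b$ letters are full. They contain no $4b$-th power of a non-empty word. Indeed, the $4b$-th power of a word with $j$ letters has period $jb$ and would contain $3j$ consecutive tiles, while the Thue--Morse sequence is cube-free.

Call a finite graph with edges labelled by $a_1^{\pm1},\ldots,a_n^{\pm1}$ \emph{deficient} if it is folded (edges leaving a vertex have distinct labels), has first Betti number at most $n$, has at most two leaves, and is not the rose with $n$ petals.

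\begin{lem}\label{Lem:w}
For every $m\ge1$, there is a test word $w_m$ that labels no path in a deficient graph with at most $2bm(3n+1)$ edges.
\end{lem}

\begin{proof}
There are finitely many such graphs with a chosen initial vertex, and we deal with them one at a time by appending tiles. It suffices to show that, for any vertex $x$ of a deficient graph and any $\varepsilon$, some tile of type $\varepsilon$ cannot be read from $x$.

Call a vertex \emph{complete} if it has valence $2n$. As $\sum_v(\deg v-2)\le 2n-2$, at most two vertices are complete, and some vertex is not. We may assume that $f_\varepsilon$ labels a path from $x$ to a vertex $x'$. A shortest path from $x'$ to an incomplete vertex has a label $z$ with at most two letters. If $f_\varepsilon z$ is not reduced, take a letter $c$ such that $c^{\pm1}$ differ from the last letter of $f_\varepsilon$. Reading $c^2$ from $x'$, we either meet an incomplete vertex or return to $x'$; in the latter case, we continue with $z$. In all cases, a reduced continuation of $f_\varepsilon$ by at most four letters leads to an incomplete vertex. We append a letter missing at this vertex and extend the result to a tile.
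\end{proof}

We fix the words $w_m$. For $N\lhd F$, let $X_N=N\backslash X$. Its vertices are the cosets $N\alpha$, $\alpha\in A$, and an edge labelled $s\in S$ goes from $v$ to $vs$. The vertex $N$ is denoted by $o$. For $v=N\alpha$, put
$$
N_v=\alpha^{-1}N\alpha=\{\beta\in A\mid v\beta=v\}.
$$
Then $N_v\lhd F$, and the based labelled graphs $(X_N,v)$ and $(X_{N_v},o)$ are isomorphic. The group $F/N$ acts on $X_N$ on the left, freely on vertices. Its orbits are the sets $vF$, and $N_v$ is constant on each orbit. The sets $v\gt$ are called \emph{$t$-lines}.

Let $u=(u_1,\ldots,u_n)\in F^n$ and $s\in F$. A \emph{carrier of $(u;s)$ modulo $N$} is a finite graph $\Gamma$ with edges labelled by elements of $S$ and with two marked vertices $\ast,\ast'$, possibly equal, such that:
\begin{itemize}
\item $\pi_1(\Gamma,\ast)$ is generated by $n$ loops whose labels represent elements of $Nu_1,\ldots,Nu_n$;
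\item the label of some path from $\ast$ to $\ast'$ represents an element of $Ns$.
\end{itemize}
We denote by $|\Gamma|$ the number of edges and by $c_N(u;s)$ its minimum over all carriers. Reading labels from $\ast$ defines the \emph{developing map} from the universal cover of $\Gamma$ to $X_N$. It sends the base point to $o$ and is equivariant with respect to $\pi_1(\Gamma,\ast)\to\langle u\rangle N/N$. The carrier is \emph{$K$-straight} if paths without backtracking develop to $K$-straight paths.

Unmarked leaves can always be removed from a carrier, so we assume that there are none. An \emph{arc} is a maximal path whose interior vertices are unmarked and have valence $2$. By an Euler characteristic count, a carrier has at most $3n+1$ arcs. Finally, a tuple $u$ is \emph{$N$-proper} if $\langle u\rangle N\ne F$.

\begin{defn}\label{Def:adm}
An $A$-invariant set $\mathcal N\subseteq\G_n$ is \emph{admissible} if there are a constant $K\ge1$ and finite sets $\Phi(h)\subseteq A$, $h\in F$, such that the following holds for every $N\in\mathcal N$.
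\begin{enumerate}
\item[(A1)] $X_N$ is $K$-hyperbolic.
\item[(A2)] $d(v,vt^k)=|t^k|$ for all vertices $v$ and all $k$. Distinct $t$-lines have overlap at most $K$.
\item[(A3)] $\omega(v,vw_m;\lambda)\le K$ for all $v$, all $m$, and all $t$-lines $\lambda$.
\item[(A4)] For all $h\in F$, every $t$-line $\lambda$ with $\omega(o,oh;\lambda)>K$ meets $o\Phi(h)$.
\item[(A5)] Every $u\in F^n$ either is congruent modulo $N$ to a basis of $F$, or is $N$-proper and generates a free subgroup of $F/N$.
\item[(A6)] If $u$ is $N$-proper and $s\in F$, then $(u;s)$ has a $K$-straight carrier modulo $N$ with at most $c_N(u;s)+K$ edges.
\item[(A7)] If $u$ is $N$-proper, then $c_N(u;w_m)\ge m-K$ for all $m$.
\end{enumerate}
\end{defn}

We record two consequences. First, for $\alpha\in A$,
\begin{equation}\label{Eq:mal}
\alpha t^i\alpha^{-1}\in Nt^j,\ i\ne0\quad\Longrightarrow\quad\alpha\in N\gt.
\end{equation}
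Indeed, $o\alpha t^{ki}=ot^{kj}\alpha$ for all $k$, so the $t$-lines through $o$ and $o\alpha$ have infinite overlap and must coincide. Second, (A7) for $u=(1,\ldots,1)$ and (A3) give
\begin{equation}\label{Eq:wm}
d(v,vw_m)\ge m-K,\qquad\text{and}\qquad w_m\notin N\gt\ \text{ if } m>2K.
\end{equation}

\begin{prop}\label{Prop:base}
The set consisting of the trivial subgroup is admissible.
\end{prop}

\begin{proof}
Condition (A1) is Lemma \ref{Lem:X}, and (A5) holds because $F$ is Hopfian and its subgroups are free.

Conditions (A2)--(A4) follow from Lemma \ref{Lem:per}. If $\omega(\gt;\alpha\gt)$ is large enough, the axes of $t$ and $\alpha(t)$ in $T$ share a segment longer than the sum of their periods. Then these elements commute, so $\alpha(t)=t^{\pm1}$ and $\alpha\in\gt$. This gives (A2). Condition (A3) holds since test words contain no $4b$-th powers. If $\omega(1,h;\alpha\gt)$ is large enough, $[1,h]_T$ contains a period of the axis of $\alpha(t)$. This leaves finitely many possibilities for $\alpha(t)$, each of which determines $\alpha\gt$. So (A4) holds.

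To prove (A6), put $U=\langle u\rangle$. Let $\Delta\subseteq U\backslash T$ be the image of the convex hull of $U\cup Us$, with marked vertices $U$ and $Us$. It is a carrier of $(u;s)$. Replacing each arc by a path labelled by a shortest word in $S$ with the same value, we obtain a carrier $\Delta'$. It is $O(1)$-straight by Lemma \ref{Lem:X}. We show that $|\Delta'|\le|\Gamma|+O(n)$ for every carrier $\Gamma$ of $(u;s)$.

For each endpoint $x$ of an arc of $\Gamma$, choose $s_x\in S\cup\{1\}$ so that the labels of paths from $\ast$ to $x$ lie in $Fs_x^{-1}$, with $s_x=1$ at the marked vertices. If an arc from $x$ to $y$ has label $\beta$, replace it by a path labelled by the reduced word for $s_x^{-1}\beta s_y\in F$. The new graph maps to $U\backslash T$, and its arcs become at most $3n+1$ reduced paths $p_i$. The $S$-lengths of their labels add up to at most $|\Gamma|+O(n)$. These paths cover $\Delta$, since the image of the universal cover in $T$ is connected and contains $U\cup Us$.

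The graph $U\backslash T$ consists of $\Delta$ with trees attached. Cut the arcs of $\Delta$ at the points nearest to the ends of the paths $p_i$. Each of the resulting $O(n)$ pieces is traversed entirely by some $p_i$. As geodesics of $T$ are $1$-straight, the $S$-lengths of the labels of the pieces add up to at most $|\Gamma|+O(n)$. This proves (A6).

Finally, let $U\ne F$ and $s=w_m$, and suppose that $|\Delta'|<m$. The reduced path labelled $w_m$ between the marked vertices of $\Delta$ consists of whole arcs. By Lemma \ref{Lem:X}, each of them has fewer than $2bm$ edges. Their union is a deficient graph, contrary to Lemma \ref{Lem:w}. Hence $|\Delta'|\ge m$, and (A7) follows.
\end{proof}

\paragraph{3.3. Adding a relation.}
From now on, $A$ acts on the space $\Omega$ of Theorem \ref{main} through $\Out(F)$. An \emph{admissible system} is a continuous equivariant map $\Omega\to\G_n$ with admissible image. We denote by $\ncl g$ the normal closure of $g$ in $F$.

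\begin{prop}\label{Prop:step}
Let $(N_\xi)$ be an admissible system, $a,g\in F$, and $\rho>0$. Put $\Omega_0=\{\xi\mid a,g\notin N_\xi\gt\}$, and let $V\subseteq\Omega_0$ be clopen in $\Omega$. There are an element $r\in a\ncl g$ and an admissible system $(\bar N_\xi)$ with $N_\xi\le\bar N_\xi$ such that:
\begin{enumerate}
\item[(i)] every $h\in\bar N_\xi\setminus N_\xi$ satisfies $|h|>\rho$;
\item[(ii)] for $\xi\in\Omega_0$, we have $r\in\bar N_\xi$ if and only if $\xi\in V$.
\end{enumerate}
\end{prop}

The proof occupies this subsection and the next. Let $K\ge|a|,|g|$ be an admissibility constant for $(N_\xi)$, and put $e=3n+3$. We choose parameters in the following order; none of them depends on $\xi$.
\begin{enumerate}
\item Absolute constants $C_2$ and $C_3$, with $C_2$ much larger than $C_1$ and $C_3$ much larger than $C_2$, and an integer $M>4eC_3$.
\item A large absolute multiple $D_0$ of $K$, and positive integers $k_1,\ldots,k_M$ such that the lengths $|t^{k_i}|$ are at least $D_0$ and differ pairwise by at least $D_0$.
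\item The number $D_1=\max_i|t^{k_i}|$ and, for $j=1,\ldots,e+1$,
$$
m_j=(e+7)D_j,\qquad D_{j+1}=10\,(|w_{m_j}|+D_j).
$$
\item A sufficiently large $\theta$, and positive integers $l_1,\ldots,l_M$ such that the lengths $|t^{l_i}|$ equal $\theta/2+o(\theta)$ and differ pairwise by at least $D_0$. Here and below, $o(\theta)$ refers to $\theta\to\infty$ with the earlier parameters fixed, uniformly in $\xi$.
\end{enumerate}
The exponents exist because $|t^k|$ tends to infinity with bounded increments. Put $L=M\theta$ and
$$
y_i=t^{l_i}\,g\,t^{k_i}\,w_{m_1}\,t^{k_i}\,w_{m_2}\,t^{k_i}\cdots w_{m_{e+1}}\,t^{k_i},\qquad
r=\prod_{i=1}^M y_i\,g\,y_i^{-1}\,h_i,
$$
where $h_M=a$ and $h_i=g$ for $i<M$. Clearly $r\in a\ncl g$. We call $y_igy_i^{-1}h_i$ the \emph{$i$-th block}. The element $r$ is written as a product of syllables, which alternate cyclically between powers of $t$ and the \emph{separators} $a$, $g^{\pm1}$, $w_{m_j}^{\pm1}$. Define
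$$
\bar N_\xi=\big\langle N_\xi,\ \alpha r\alpha^{-1}\ \big|\ \alpha\in A,\ \alpha^{-1}\xi\in V\big\rangle .
$$
Since $F$ acts trivially on $\Omega$, this subgroup is normal in $F$. The map $\xi\mapsto\bar N_\xi$ is equivariant.

Fix $\xi$ and write $N=N_\xi$, $\bar N=\bar N_\xi$. In $X_N$, the word ``follows'' will refer to distance $O(K)$. Call a vertex $v=N\alpha$ \emph{good} if $\alpha^{-1}\xi\in\Omega_0$. In this case, no separator lies in $N_v\gt$, by (\ref{Eq:wm}). The \emph{$r$-line} $\ell_v$ is the bi-infinite broken geodesic through $v\langle r\rangle$ with one side for each syllable of each copy of $r$. We choose the sides $F/N$-equivariantly and index $r$-lines by the sets $v\langle r\rangle$. The stabilizer of $\ell=\ell_v$ in $F/N$ is generated by $\tau_\ell=\alpha r\alpha^{-1}N$.

The sides corresponding to powers of $t$ are \emph{$t$-sides}. A $t$-side \emph{belongs to} the $t$-line containing its ends. Consecutive $t$-sides belong to distinct $t$-lines.

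\begin{lem}\label{Lem:lines}
Let $\ell$ and $\ell'$ be $r$-lines in $X_N$.
\begin{enumerate}
\item[(a)] The line $\ell$ is $O(K)$-straight. Each block has span $\theta+o(\theta)$, and $d(z,\tau_\ell z)=L+o(\theta)$ for $z\in\ell$.
\item[(b)] For every $t$-line $\lambda$, every vertex $v$, and every $m$, we have $\omega(\lambda;\ell)\le\theta$ and $\omega(v,vw_m;\ell)\le\theta$.
\item[(c)] Suppose that a subpath of $\ell$ follows $\ell'$, contains a $t$-side $\sigma$, and extends at least $D_0/2$ beyond both ends of $\sigma$. Then $\ell'$ has a $t$-side that belongs to the same $t$-line, has ends $O(K)$-close to those of $\sigma$, and has the same exponent up to sign.
\item[(d)] If $\ell\ne\ell'$, then $\omega(\ell;\ell')\le3\theta$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from (A2), (A3), and Lemma \ref{Lem:broken}, with the $t$-sides declared long.

Consider a subpath of an $r$-line that follows a geodesic with ends on a $t$-line $\lambda$. By (A2) and (A3), it shares length $O(K)$ with any side other than a $t$-side belonging to $\lambda$. In particular, it contains no whole $t$-side belonging to another $t$-line. We conclude:

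\smallskip
$(\ast)$ \emph{apart from two end pieces of length $O(K)$, such a subpath lies in a single $t$-side, which belongs to $\lambda$.}
\smallskip

This gives the first inequality in (b). The second follows from (A3), because a subpath of $\ell$ of span at least $\theta/2$ contains a piece of a $t$-side of length at least $\theta/5$.

In (c), applying $(\ast)$ to $\ell'$ gives a $t$-side $\sigma'$ that belongs to the same $t$-line as $\sigma$ and is followed by $\sigma$. Applying $(\ast)$ to $\ell$ shows that $\sigma'$ extends only $O(K)$ beyond the ends of $\sigma$. So the two lengths differ by $O(K)$. By (A2) and the choice of parameters, the exponents agree up to sign.

Suppose that $\omega(\ell;\ell')>3\theta$. Then a subpath of $\ell$ labelled $t^{-l_i}h_it^{l_{i+1}}$ (indices modulo $M$) follows $\ell'$, with the margins required in (c). The two $t$-sides of $\ell'$ provided by (c) are at distance $O(K)$, hence consecutive. Their exponents show that they also form a subpath labelled $t^{-l_i}h_it^{l_{i+1}}$, at the same position in $r$. Let $v$ and $v'$ be the initial vertices of the two sides labelled $h_i$. Then $v'=vt^k$ and $v'h_i=vh_it^{k'}$ for some $k,k'$, so $h_i^{-1}t^kh_i\in N_vt^{k'}$. By (\ref{Eq:mal}), $k=0$. Thus $v=v'$ and $\ell=\ell'$.
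\end{proof}

Let $\R$ consist of the lines $\ell_{N\alpha}$ with $\alpha^{-1}\xi\in V$. By Lemma \ref{Lem:lines}, Proposition \ref{Prop:SC} applies to $Y=X_N$ and $H=\bar N/N$, with $\bar Y=X_{\bar N}$. The notation $\ov$ now refers to this family.

\paragraph{3.4. Generating tuples in the quotient.}
The next lemma is the main step of the proof. The move in Case 1 is that of Arzhantseva and Olshanskii \cite{AO}, and Case 2 replaces their genericity argument.

\begin{lem}\label{Lem:key}
Let $s\in F$, and suppose that $u\in F^n$ is not congruent to a basis modulo $\bar N$. Then $(u;s)$ is congruent modulo $\bar N$ to some $(u';s')$ such that $u'$ is $N$-proper and $(u';s')$ has a $K$-straight carrier $\Gamma$ modulo $N$ with
$$
|\Gamma|\le c_{\bar N}(u;s)+K\qquad\text{and}\qquad\ov(Z)\le L-C_2\theta,
$$
where $Z\subseteq X_N$ is the image of the developing map.
\end{lem}

\begin{proof}
The labels in a smallest carrier of $(u;s)$ modulo $\bar N$ give a congruent $(u';s')$ with $c_N(u';s')\le c_{\bar N}(u;s)$. By (A5), $u'$ is $N$-proper. By (A6), there is a $K$-straight carrier $\Gamma$ satisfying the first inequality.

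Suppose that the second inequality fails. Then some path $p$ in $\Gamma$ without backtracking has a development $\tilde p$ that follows a line $\ell\in\R$ and has span between $L-(C_2+2)\theta$ and $L-(C_2+1)\theta$. We subdivide the arcs of $\Gamma$ at the ends of $p$. Now there are at most $e$ arcs, and $p$ is a concatenation of whole arcs. Any two developments of an arc differ by an element of $F/N$, so the span of an arc is well defined.

\smallskip
\emph{Case 1: $p$ traverses an arc $\sigma$ of span at least $C_3\theta$.} We first show that it does so only once. Otherwise $\tilde p$ contains, at different places, developments $\tilde\sigma$ and $f\tilde\sigma$, where $f\in F/N$ and orientations are ignored. Then $\omega(\ell;f\ell)>3\theta$, so $f\in\langle\tau_\ell\rangle$ by Lemma \ref{Lem:lines}(d). Straightness of $\tilde p$ excludes $f=1$. A non-trivial power of $\tau_\ell$ moves the points of $\tilde\sigma$ by at least $L-O(\theta)$, which exceeds the diameter of $\tilde p$. So $\sigma$ is traversed once.

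Let $v_1,v_2$ be the initial and terminal vertices of $\tilde p$. For a suitable sign, $0<d(v_2,\tau_\ell^{\pm1}v_1)\le 2C_2\theta$. Attach to $\Gamma$ a new path $q$ from the end of $p$ to its beginning, with the label of a geodesic from $v_2$ to $\tau_\ell^{\pm1}v_1$. All developments of the loop $pq$ close up in $X_{\bar N}$. Now delete the interior of $\sigma$ and call the result $\Gamma'$.

Since $pq$ traverses $\sigma$ exactly once, rerouting $\sigma$ along the rest of this loop is a homotopy equivalence $\Gamma\to\Gamma'$. It fixes the marked vertices and preserves the labels of paths between them modulo $\bar N$. So $\Gamma'$ is a carrier of $(u;s)$ modulo $\bar N$. However,
$$
|\Gamma'|\le|\Gamma|-(C_3-2C_2)\theta<c_{\bar N}(u;s),
$$
a contradiction.

\smallskip
\emph{Case 2: all arcs of $p$ have span less than $C_3\theta$.} As there are at most $e$ arcs, we can fix $j\in\{1,\ldots,e+1\}$ such that no arc has span in $(D_j,D_{j+1}]$. The path $\tilde p$ runs along at least $M/2$ whole blocks of $\ell$, and their indices are distinct. Consider one of them, with index $i$, and its side $[v,vw_{m_j}]$ coming from $y_i$. By (\ref{Eq:wm}), this side is longer than $2D_j$. Take the two points of this side at distance $D_j$ from its ends, and let $z_1,z_2$ be vertices of $\tilde p$ that are $O(K)$-close to them. Let $\tilde p'$ be the smallest subpath of $\tilde p$ that contains $z_1,z_2$ and consists of whole arcs.

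We claim that some arc of $\tilde p'$ has span greater than $D_{j+1}$. If not, all these arcs have span at most $D_j$, and the ends of $\tilde p'$ are within $2D_j+O(K)$ of $v$ and $vw_{m_j}$. Take the subgraph of $\Gamma$ formed by these arcs, and replace each arc by a path of length at most $D_j$ whose developments have the same ends. Attach two paths, labelled as geodesics joining the ends of $\tilde p'$ to $v$ and $vw_{m_j}$, and mark their free ends.

The resulting graph has at most $(e+5)D_j$ edges, and its fundamental group is generated by $n$ loops. Developed from $v=N\alpha$, any loop at the first marked vertex ends in the $\langle u'\rangle$-orbit of $v$. Hence its label lies in $\alpha^{-1}\langle u'\rangle N\alpha$, which is a proper subgroup of $F$ containing $N_v$. We have constructed a carrier of $(u'';w_{m_j})$ modulo $N_v$ for some $N_v$-proper tuple $u''$. As $(e+5)D_j<m_j-K$, this contradicts (A7) for $N_v$ and proves the claim.

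Let $\sigma_i\subseteq\tilde p$ be the developed arc given by the claim. It contains a point between $z_1$ and $z_2$ and extends at least $D_{j+1}/2$ from this point in some direction. Therefore it runs along one of the two sides labelled $t^{k_i}$ adjacent to $[v,vw_{m_j}]$, with a margin of at least $D_0-O(K)$ at both ends.

Suppose that $\sigma_i$ and $\sigma_{i'}$ come from the same arc of $\Gamma$, so that $\sigma_i=f\sigma_{i'}$ for some $f\in F/N$. Lemma \ref{Lem:lines}(c), applied to $f\ell$ and $\ell$, shows that $\sigma_i$ runs along a side of $\ell$ with exponent $\pm k_{i'}$. Such a side lies in a block with index $i'$. But $\sigma_i$ has span less than $C_3\theta$, so it runs along parts of at most $2C_3$ blocks. Thus each arc of $\Gamma$ serves at most $2C_3$ indices, and $M/2\le2eC_3$. This contradicts the choice of $M$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:step}]
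By Proposition \ref{Prop:SC}(a) and the choice of $C_2$, for vertices $x,y$ of $X_N$ we have
\begin{equation}\label{Eq:inj}
\bar x=\bar y\ \text{ and }\ \ov(x,y)\le L-(C_2-1)\theta\quad\Longrightarrow\quad x=y.
\end{equation}
This gives (i) for large $\theta$. If $\xi\in V$, then $r\in\bar N$ by definition. If $\xi\in\Omega_0\setminus V$, the $r$-line $\ell_o$ is not in $\R$. Then $\ov(o,or)\le3\theta$ and $o\ne or$ by Lemma \ref{Lem:lines}, so $r\notin\bar N$. This proves (ii).

We now check admissibility. All new constants will depend only on $K$ and $L$, and hence not on $\xi$.

\smallskip
\emph{Conditions (A1)--(A3).} Condition (A1) is Proposition \ref{Prop:SC}(c). Let $y$ be a point of the $H$-orbit of $vt^k$ closest to $v$. Then $\ov(v,y)\le L/2+C_1\theta$ by Proposition \ref{Prop:SC}(b), and $\ov(v,vt^k)\le\theta$. By (\ref{Eq:inj}), $y=vt^k$. This is the first part of (A2). The second part and (A3) follow from Lemma \ref{Lem:lines}(b) and Proposition \ref{Prop:SC}(e), since any lifts of distinct $t$-lines are distinct.

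\smallskip
\emph{Conditions (A5)--(A7).} Suppose that $u$ is not congruent to a basis modulo $\bar N$, and apply Lemma \ref{Lem:key}. The set $Z$ contains $o\langle u'\rangle$ and $os'$, and it injects in $X_{\bar N}$ by (\ref{Eq:inj}). So the image of $\langle u\rangle$ in $F/\bar N$ is isomorphic to the free group $\langle u'\rangle N/N$. If $a_i\in\bar Nh$ for some $h\in\langle u'\rangle$, then $\ov(oa_i,oh)\le L-C_2\theta+1$, whence $a_i\in Nh$. As $u'$ is $N$-proper, it follows that $u$ is $\bar N$-proper. This proves (A5).

The graph $\Gamma$ is a carrier of $(u;s)$ modulo $\bar N$, and it is $O_L(1)$-straight as such by Proposition \ref{Prop:SC}(d). This gives (A6). If $s=w_m$, then $\ov(os',ow_m)\le L-C_2\theta+\theta$, so $os'=ow_m$ by (\ref{Eq:inj}). Therefore
$$
m-K\le c_N(u';w_m)\le|\Gamma|\le c_{\bar N}(u;w_m)+K,
$$
which gives (A7).

\smallskip
\emph{Continuity and (A4).} Let $h\in F$ and suppose that $\omega(o,oh;\ell)>2L/3$ for some $\ell\in\R$. Then a whole side of $\ell$ labelled $t^{l_i}$ follows $[o,oh]$. By (A4), the initial vertex of this side is $o\phi t^k$ with $\phi\in\Phi(h)$. By (A2), $|k|\le|t^k|\le|\phi|+|h|+\theta$. Hence $\ell=\ell_{o\alpha}$, where $\alpha=\phi t^k\beta^{-1}$ and $\beta$ is a product of initial syllables of $r$. Thus $\alpha$ lies in a finite set that depends on $h$ but not on $\xi$. Moreover, $\xi\in\alpha V$, and by Proposition \ref{Prop:SC}(b) one of the elements $h'=\alpha r^{\pm1}\alpha^{-1}h$ satisfies $d(o,oh')<d(o,oh)$.

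This reduction can be repeated at most $|h|$ times. List all sequences of at most $|h|$ steps allowed by the finite sets above. For each sequence, record the resulting element $g_j\in F$ and the intersection $V_j$ of the sets $\alpha V$ used along the way ($V_j=\Omega$ for the empty sequence). We obtain a finite list, independent of $\xi$, with two properties:
\begin{itemize}
\item $V_j$ is clopen, and $g_j\in\bar N_\xi h$ for all $\xi\in V_j$;
\item every $\xi$ lies in some $V_j$ for which $\ov(o,og_j)\le2L/3$ in $X_{N_\xi}$.
\end{itemize}
By (\ref{Eq:inj}), the set
$$
\{\xi\mid h\in\bar N_\xi\}=\bigcup_j\{\xi\in V_j\mid g_j\in N_\xi\}
$$
is clopen. So $\xi\mapsto\bar N_\xi$ is continuous. Finally, for $\xi$ and $j$ as in the second property, Proposition \ref{Prop:SC}(e) shows that a $t$-line of $X_{\bar N}$ having sufficiently large overlap with $(\bar o,\bar oh)$ has a lift whose overlap with $(o,og_j)$ exceeds $K$. Hence (A4) holds with the finite set $\bigcup_j\Phi(g_j)$.
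\end{proof}

\paragraph{3.5. Passing to the limit.}
We now apply Proposition \ref{Prop:step} countably many times.

\begin{proof}[Proof of Theorem \ref{main}]
Enumerate all triples $(a,g,U)$, where $a\in\{a_1,\ldots,a_n\}$, $g\in F$, and $U\subseteq\Omega$ is clopen. We construct admissible systems $(N^k_\xi)$, starting with $N^0_\xi=\{1\}$ (Proposition \ref{Prop:base}).

Let $(a,g,U)$ be the $k$-th triple and let $\Omega_0=\{\xi\mid a,g\notin N^{k-1}_\xi\gt\}$. By (A2), $h\in N_\xi^{k-1}t^i$ implies $|i|\le|h|$, so $\Omega_0$ is clopen. Apply Proposition \ref{Prop:step} with $V=U\cap\Omega_0$ and with $\rho$ larger than $k+1$ and than the lengths of all previous relators. This gives a relator $r_k$ and the system $(N^k_\xi)$. Put $N_\xi=\bigcup_kN^k_\xi$.

By (i), $N_\xi$ contains no non-trivial element of length at most $2$. Consequently,
\begin{equation}\label{Eq:ai}
a_i\notin N_\xi\gt\quad\text{for all $i$ and $\xi$}.
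\end{equation}
Indeed, $a_i\in N_\xi t^j$ would give $|t^j|\le1$ by (A2), and then $a_i=t^j$ in $F$, which is false.

The map $\xi\mapsto N_\xi$ is equivariant. It is continuous because, for $k\ge|h|$, we have $h\in N_\xi$ if and only if $h\in N^k_\xi$. Given $\xi\ne\eta$, take a clopen set $U$ containing $\xi$ but not $\eta$, and let $(a_1,a_1,U)$ be the $k$-th triple. At this step $\Omega_0=\Omega$ by (\ref{Eq:ai}), so $r_k\in N^k_\xi\setminus N^k_\eta$. By the choice of $\rho$ at later steps, $r_k\notin N_\eta$. Thus the map is injective.

(b) A tuple $u\in F^n$ that generates $G_\xi$ already generates some $F/N^k_\xi$. By (A5), it is congruent to a basis of $F$, so its image is Nielsen equivalent to that of $(a_1,\ldots,a_n)$. If $u$ does not generate $G_\xi$, the groups $\langle u\rangle N^k_\xi/N^k_\xi$ are free of rank at most $n$, and each maps onto the next. Their ranks stabilize, after which the maps are isomorphisms by the Hopf property. So $u$ generates a free subgroup of $G_\xi$.

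(a) The image of $t$ has infinite order by (A2). Let $g\in F\setminus N_\xi$. By (\ref{Eq:mal}) and (\ref{Eq:ai}), the elements $g$ and $a_1ga_1^{-1}$ cannot both lie in $N_\xi\gt$. Let $g'$ be one of them that does not. The step for $(a_i,g',\Omega)$ puts an element of $a_i\ncl g$ in $N_\xi$. As this holds for every $i$, the image of $g$ normally generates $G_\xi$. So $G_\xi$ is simple.

If $G_\xi$ had a generating $n$-tuple with trivial last entry, (b) would give $\alpha(a_n)\in N_\xi$ for some $\alpha\in A$. Then $a_n\in N_{\alpha^{-1}\xi}$, contrary to (\ref{Eq:ai}). Thus $\rk(G_\xi)=n$. In particular, cyclic subgroups are proper, hence free by (b), and $G_\xi$ is torsion-free.

(c) Let $\pi\colon F\to G_\xi$ be the quotient map. By (b), every epimorphism $F\to G_\xi$ has the form $\pi\circ\alpha$ with $\alpha\in A$. Its kernel is $N_{\alpha^{-1}\xi}$, which gives the description of $[G_\xi]_n$. Since $\xi\mapsto N_\xi$ is injective, it also follows that every automorphism of $G_\xi$ is induced by some $\alpha\in A$ fixing $\xi$. If such an $\alpha$ induces the identity, then $\alpha t\alpha^{-1}\in N_\xi^kt$ for some $k$, and $\alpha\in F$ by (\ref{Eq:mal}). Therefore the natural map from the stabilizer of $\xi$ in $\Out(F)$ to $\Out(G_\xi)$ is an isomorphism.
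\end{proof}

\section{Invariant measures and the isomorphism relation on $\G_n$}\label{Sec:App}

\paragraph{4.1. Isomorphism-invariant measures.}
Write $Q=\Out(F_n)$. Part (c) of Theorem \ref{main} turns $Q$-invariant measures on $\Omega$ into isomorphism-invariant measures on $\G_n$.

\begin{proof}[Proof of Corollary \ref{Cor1}]
Let $Q$ act on a standard probability space $(Z,\nu)$ preserving $\nu$, and fix a Borel injection $\iota\colon Z\to2^\NN$. The map $z\mapsto(\iota(q^{-1}z))_{q\in Q}$ is an equivariant Borel injection of $Z$ into the shift $\Omega=(2^\NN)^Q$. Compose it with the embedding provided by Theorem \ref{main}, and let $\mu$ be the image of $\nu$. The actions on $(Z,\nu)$ and $(\G_n,\mu)$ are isomorphic.

The image of $\Omega$ has full measure, consists of infinite simple groups, and is a union of isomorphism classes, each of which is a single orbit. On this set, a partial Borel bijection preserving isomorphism types splits into countably many restrictions of elements of $Q$. Hence it preserves $\mu$. For the last assertion, take $\Omega=2^Q$ and push forward the Bernoulli measures with parameters in $(0,1)$. They are pairwise distinct, non-atomic, and mixing.
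\end{proof}

\begin{rem}
The number of generators has to stay fixed here: every non-atomic, $Q$-invariant probability measure $\mu$ on $\G_n$ vanishes on the clopen set $\{N\mid a_n\in N\}$, the standard copy of $\G_{n-1}$.

To see this, discard the countably many finite marked groups from this set and call the rest $B$. For $N\in B$, choose elements $v_k(N)\in F_{n-1}$, $k\in\NN$, that are distinct modulo $N$ and depend on $N$ in a Borel way. Let $\psi_k(N)$ be the image of $N$ under the automorphism that fixes $F_{n-1}$ and sends $a_n$ to $a_nv_k(N)$. The subgroup $\psi_k(N)$ determines $N\cap F_{n-1}$, hence $N$, and then $k$. So the maps $\psi_k$ are measure preserving injections with disjoint images, and $\mu(B)=0$.

In particular, the support of $\mu$ misses a marking of $F_{n-1}$. For $n\ge3$, it therefore cannot contain all non-cyclic, torsion-free, hyperbolic marked groups. This answers \cite[Question 4.5]{Osi}, as stated, in the negative for $n\ge 3$. The argument does not settle the case $n=2$.
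\end{rem}

\paragraph{4.2. Two applications to simple groups.}
The remaining corollaries come from the one-point system and from the Bernoulli shift.

\begin{proof}[Proof of Corollary \ref{Cor2}]
Apply Theorem \ref{main} to the one-point space, and let $G$ be the resulting group. All epimorphisms $F_n\to G$ have the same kernel, so $\Aut(G)$ is transitive on generating $n$-tuples. The two coordinates of an epimorphism $F_n\to G\times G$ would have different kernels. Hence $\rk(G^k)\ge n+1$ for $k\ge2$. The opposite inequality is the theorem of Wiegold and Wilson \cite{WW} quoted in the introduction.
\end{proof}

Recall that a countable Borel equivalence relation is \emph{universal} if every countable Borel equivalence relation is Borel reducible to it.

\begin{proof}[Proof of Corollary \ref{Cor3}]
Simple groups form a Borel subset of $\G_n$, on which isomorphism is a countable Borel equivalence relation. By \cite[Section 1]{DJK}, the orbit relation of the shift $Q\curvearrowright2^Q$ is universal whenever the countable group $Q$ contains $F_2$. This applies to $Q=\Out(F_n)$, which maps onto $GL(n,\ZZ)$. Theorem \ref{main} for $\Omega=2^Q$ gives a continuous reduction of this relation to isomorphism of simple groups.
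\end{proof}

\end{document}
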